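\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Ot}{\widetilde\Omega}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Single-logarithmic interior stability from one boundary patch\\ for Lipschitz conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
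We show that in dimension $n\ge3$ a Lipschitz conductivity is determined by the Dirichlet to Neumann map on an arbitrary open portion of a Lipschitz boundary. The stability is single-logarithmic on every compact subset, and double-logarithmic up to the boundary. The conductivity is not assumed to be known anywhere. The proof is a quantitative continuation, towards the diagonal, of a kernel which solves one conductivity equation in each of its two variables.
\end{abstract}

\section{Introduction}

We study the stability of the Calder\'on problem when voltages are applied and currents are measured on the same open portion $\Sigma$ of the boundary of a body $\Om\subset\R^n$, $n\ge3$. With full data the modulus of continuity is a negative power of the logarithm of the error. This is due to Alessandrini \cite{A} and, for $C^{1,\alpha}$ conductivities, to Caro, Garc\'ia and Reyes \cite{CGR}. Mandache \cite{M} showed that only the power can be improved. Uniqueness with full data holds for Lipschitz conductivities \cite{CR} and somewhat beyond \cite{CJLT}. With partial data, the uniqueness theorems \cite{BU,KSU,I} and the corresponding stability estimates \cite{HW1,CDR,HW2} require a special geometry.

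For an arbitrary $\Sigma$, a single logarithm was obtained by Alessandrini and Kim \cite{AK} for $W^{2,\infty}$ conductivities, and in \cite{F,RS} for the Schr\"odinger equation. All these results assume that the coefficient is known near the whole boundary. Without this assumption even uniqueness was open until 2026. Then Uhlmann and Wang \cite{UW} obtained a result near $\Sigma$ in dimension three, and a preprint of OpenAI \cite{O} established uniqueness for $C^\infty$ metrics and conductivities. We know of no stability estimate in that generality.

Here we remove from the theorem of \cite{AK} the assumption that the conductivity is known near the boundary, and we lower the regularity to Lipschitz. Theorem \ref{main} gives a single logarithm at every interior point. It also gives uniqueness from one patch for Lipschitz conductivities on Lipschitz domains and, even for full data, stability below the class of \cite{CGR}. Our exponent degenerates at the boundary, so that in $L^\infty(\Om)$ we only get a double logarithm. We have not been able to decide whether a single logarithm holds up to the inaccessible boundary.

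The main object is a mixed kernel $K(x,y)$, which solves the first conductivity equation in $x$ and the second one in $y$, and which near $\Sigma$ is close to both Green's functions. The plan is that of \cite{O}: continue such a kernel from a cross by means of common bases, as in \cite{Z}, then continue it towards the diagonal, and control its singularity on shrinking spheres. No result of \cite{O} is used. What we add are two estimates which are quantitative and need only one derivative of the coefficients. Both use a conformally flat metric of negative curvature. The first is a Hartogs theorem with errors, based on the Morrey--Kohn--H\"ormander identity \cite{H}. If $\ve$ is the measurement error, it brings $K$ within distance $|\log\ve|^{-c}$ of the diagonal. The second is a Carleman estimate outside a tube around the diagonal. It comes from an energy identity for the ultrahyperbolic operator, in the spirit of \cite{PS,Am}, and it shows that the singularity of $K$ is essentially that of a Green's function.

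Section \ref{prel} contains the assumptions and the main theorem. In Section \ref{proofmain} we reduce it to a propagation statement, Theorem \ref{step}, which is proved in Section \ref{core}. The two estimates are proved in Sections \ref{sechartogs} and \ref{seccarleman}.

\section{Notation and main assumptions}\label{prel}

We write $x=(x',x_n)$ for points of $\R^n$, $n\ge3$, and $B_r(x)$ for open balls, with $B_r=B_r(0)$. The norm of $L^2(S)$ is denoted by $\|\cdot\|_S$. The set $\Om\subset\R^n$ is bounded, open and connected, and $\Sigma$ is an open subset of $\p\Om$.

\begin{defn}
The boundary $\p\Om$ is of \emph{Lipschitz class} with constants $\rho_0,M_0$ if every $P\in\p\Om$ can be moved to the origin by a rigid motion so that, in the cylinder $\{|x'|<\rho_0/M_0,\ |x_n|<\rho_0\}$, the set $\Om$ is the epigraph of a function with Lipschitz constant at most $M_0$.
\end{defn}

\begin{defn}\label{size}
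The portion $\Sigma$ has \emph{size at least} $d_0\in(0,\rho_0]$ if it contains $\p\Om\cap B_{d_0}(P)$ for some $P\in\p\Om$.
\end{defn}

We assume both properties. On the conductivities we only require
\begin{equation}\label{apriori}
\lambda\le\ga\le\lambda^{-1},\qquad |\nabla\ga|\le E\qquad\text{in }\Om .
\end{equation}

\begin{defn}
Let $H^{1/2}_{co}(\Sigma)$ consist of the elements of $H^{1/2}(\p\Om)$ supported in $\Sigma$. The \emph{local Dirichlet to Neumann map} sends this space to its dual by
\[
\langle\Lambda^\Sigma_\ga\varphi,\psi\rangle=\int_\Om\ga\nabla u\cdot\nabla v ,
\]
where $u,v\in H^1(\Om)$ have traces $\varphi,\psi$ and $\dv(\ga\nabla u)=0$. We denote the operator norm by $\|\cdot\|_*$.
\end{defn}

The \emph{geometric data} are $n$, $M_0$, $d_0/\rho_0$ and $\diam(\Om)/\rho_0$. The \emph{a-priori data} are these together with $\rho_0,\lambda,E$. We put
\[
h(x)=\dist(x,\p\Om)/\diam(\Om).
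\]

\begin{thm}\label{main}
Let $\ga_1,\ga_2$ satisfy \eqref{apriori} and $\|\Lambda^\Sigma_{\ga_1}-\Lambda^\Sigma_{\ga_2}\|_*\le\ve$, where $0<\ve<e^{-e}$. Then
\begin{equation}\label{mainest}
|\ga_1(x)-\ga_2(x)|\le C\,|\log\ve|^{-\alpha h(x)^p}\qquad\text{for every }x\in\Om .
\end{equation}
Here $\alpha,p>0$ depend only on the geometric data, and $C$ only on the a-priori data.
\end{thm}

\begin{cor}\label{cor}
Under the same assumptions, for every $D\subset\subset\Om$,
\[
\|\ga_1-\ga_2\|_{L^\infty(D)}\le C|\log\ve|^{-\alpha\inf_Dh^p},\qquad
\|\ga_1-\ga_2\|_{L^\infty(\Om)}\le C\big(\log|\log\ve|\big)^{-1/(2p)} .
\]
In particular, $\Lambda^\Sigma_{\ga_1}=\Lambda^\Sigma_{\ga_2}$ implies $\ga_1=\ga_2$.
\end{cor}

\begin{rem}
If $\ga_1=\ga_2$ outside $D$, the first estimate holds in all of $\Om$. This is the estimate of \cite{AK}, now for Lipschitz conductivities. Our exponent depends on the geometric data and on $D$, whereas under the stronger assumptions of \cite{AK} it depends on $n$ alone.
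\end{rem}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first enlarge the domain, as in \cite{AK}. Near the point $P$ of Definition \ref{size}, lower the graph which describes $\p\Om$ by a small Lipschitz bump. This gives a connected Lipschitz domain $\Ot=\Om\cup\Sigma_0\cup\mathcal A$, where $\mathcal A$ is the added cap and $\Sigma_0\subset\p\Om\cap B_{d_0/2}(P)$ is its base. The cap contains a ball $B_{8\rho_1}(Q)$. The ratio $\rho_1/\rho_0$ and the Lipschitz character of $\Ot$ are controlled by the geometric data.

By the Lipschitz stability of boundary values \cite[Theorem 2.1]{AG}, we have $|\ga_1-\ga_2|\le C\ve$ on $\Sigma_0$. Extend each $\ga_j$ to $\mathcal A$ so that it is constant on vertical lines. Then replace $\ga_2$ by $\ga_1$ near $Q$, using a cutoff supported in $\mathcal A$. Now \eqref{apriori} holds in $\Ot$ with a larger $E$, and
\begin{equation}\label{cap}
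|\ga_1-\ga_2|\le C\ve\ \text{ in }\mathcal A,\qquad \ga_1=\ga_2\ \text{ in }B_{4\rho_1}(Q).
\end{equation}

Let $G_j$ be the Green's function of $-\dv(\ga_j\nabla\,\cdot\,)$ in $\Ot$. We use the following standard bounds, see \cite{LSW} and \cite[Section 3]{AG}. We have $0\le G_j(x,y)\le C|x-y|^{2-n}$, and the energy of $G_j(\cdot,y)$ outside $B_r(y)$ is at most $Cr^{2-n}$. If $B_8\subset\Ot$, then
\begin{align}
|\nabla_yG_j(x,y)|&\le C\min\{1,|x-y|\}^{1-n}&&(x\in\Ot,\ y\in B_2),\label{grad}\\
\big|G_j(x,y)-c_n\ga_j(y)^{-1}|x-y|^{2-n}\big|&\le C|x-y|^{5/2-n}&&(x,y\in B_1),\label{asym}
\end{align}
where $c_n>0$ is a dimensional constant.

For functions of $(x,y)\in\Ot^2$ we set
\[
L_1=\dv_x(\ga_1(x)\nabla_x),\qquad L_2=\dv_y(\ga_2(y)\nabla_y),\qquad LK=(L_1K,L_2K).
\]
Let $\cD$ be the space of all $K\in H^1_0(\Ot^2)$ with $\Delta_xK,\Delta_yK\in L^2$. Its elements are locally in $H^2$, and $LK\in L^2$ for $K\in\cD$.

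\begin{defn}\label{good}
Let $N\ge1$ and put
\[
\cR=\{(x,y)\in\Ot^2:\ y\in B_1,\ |x-y|>1/N\},\qquad \cR'=\{(x,y):(y,x)\in\cR\}.
\]
The ball $B_1\subset\Ot$ is \emph{$N$-good} if there is $K\in\cD$ with
\[
\|LK\|_{\cR\cup\cR'}\le e^{-N},\qquad \|K-G_1\|_{\cR}+\|K-G_2\|_{\cR'}\le 1/N .
\]
Any other ball is $N$-good if it becomes so after the translation and dilation which turn it into $B_1$. Here $G_1,G_2$ are the Green's functions of the rescaled problem.
\end{defn}

The following is our main tool.

\begin{thm}\label{step}
There are $\kappa,\theta\in(0,1)$ depending only on $n$, and $C_0$ depending only on the a-priori data, with the following property. Suppose that $B_\rho(z)$ is $N$-good, that $B_{8\rho}(z)\subset\Ot$, and that $\log N\ge C_0+\diam(\Ot)/\rho$. Then every ball of radius at least $\rho/2$ contained in $B_{(1+\kappa)\rho}(z)$ is $N^\theta$-good.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
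Let $N=\frac12|\log\ve|$. For $x,y\in B_{3\rho_1}(Q)$ we have
\[
S(x,y):=G_1(x,y)-G_2(x,y)=\int_{\Ot}(\ga_2-\ga_1)\nabla G_1(\cdot,x)\cdot\nabla G_2(\cdot,y).
\]
The integral over $\Om$ equals $\langle(\Lambda^\Sigma_{\ga_2}-\Lambda^\Sigma_{\ga_1})G_1(\cdot,x),G_2(\cdot,y)\rangle$. The integral over $\mathcal A$ is controlled by \eqref{cap}. Hence $|S|\le C\ve$ and $LS=0$ in $B_{3\rho_1}(Q)^2$.

Rescale $B_{\rho_1}(Q)$ to $B_1$ and take $\chi\in C^\infty_c(B_2)$ with $\chi=1$ in $B_1$. Let $K$ be $G_2+\chi(y)(G_1-G_2)$, cut off inside $\{|x-y|<1/N\}$. On $\cR$ we have $K=G_1$ and $LK=0$. On $\cR'$ both $K-G_2$ and $LK=(0,[L_2,\chi]S)$ are $O(\ve)$. So $B_{\rho_1}(Q)$ is $N$-good when $\ve$ is small.

Fix $x\in\Om$ and write $h=h(x)$. Since $\Ot$ is Lipschitz, there is a Harnack chain $z_0=Q,z_1,\dots,z_J=x$ with
\[
r_i:=\rho_1\frac{\dist(z_i,\p\Ot)}{\dist(Q,\p\Ot)}\ge\frac{h\diam(\Ot)}{C'},\qquad |z_{i+1}-z_i|\le\frac{\kappa r_i}2,\qquad J\le C'(1+|\log h|),
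\]
where $C'$ depends only on the geometric data. Thus $\theta^J\ge\alpha_1h^{p-1}$, with $\alpha_1>0$ and $p>1$ depending only on the geometric data. Put $\alpha=\alpha_1/8$, and let $C_1$ be large in terms of the a-priori data.

If $\alpha_1h^p\log N<C_1$, then \eqref{mainest} follows from \eqref{apriori}. Otherwise $\theta^i\log N\ge C_1/h$ for all $i\le J$, and Theorem \ref{step} applies $J$ times. It shows that $B_{r_J}(x)$ is $N'$-good, with $N'=N^{\theta^J}$. Rescale this ball to $B_1$. Then $\|G_1-G_2\|_{\cR\cap\cR'}\le1/N'$. Averaging \eqref{asym} over $\{|y|<s,\ s<|x-y|<2s\}$ with $s=N'^{-1/4}$, we get
\[
|\ga_1(0)^{-1}-\ga_2(0)^{-1}|\le C\big(s^{1/2}+s^{-2}/N'\big)\le CN'^{-1/8}.
\]
This proves \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first estimate is immediate. For small $s$, every point of $\Om$ is joined by a segment in $\Om$ of length at most $Cs$ to a point where $h\ge s$. Hence $|\ga_1-\ga_2|\le Cs+C\exp(-\alpha s^p\log|\log\ve|)$ in $\Om$. Take $s=(\log|\log\ve|)^{-1/(2p)}$.
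\end{proof}

\section{Proof of Theorem \ref{step}}\label{core}

We rescale the given ball to $B_1$. Then $B_8\subset\Ot$ and $\diam\Ot\le\log N$. Let $K$ be as in Definition \ref{good}. We write $\om=|x-y|$ and $|x|\wedge|y|=\min\{|x|,|y|\}$.

From now on $c$ and $k$ denote positive constants depending only on $n$, while $C$ may also depend on the a-priori data. The letter $M$ denotes a quantity between $1$ and $\exp(C\sqrt{\log N})$. All of these may change from line to line, and $N$ is as large as needed. A function is \emph{negligible} on a set if its $L^2$ norm there is at most $\exp(-N^c)$.

We use two standard tools. The first is the Caccioppoli inequality, which bounds $\nabla F$ on a set by $Cr^{-1}\|F\|+Cr\|LF\|$ on its $r$-neighbourhood. The second is propagation of smallness in one variable. If $L_ju=f$ in $U$, then
\begin{equation}\label{three}
\|u\|_{U'}\le C\big(\|u\|_{U_0}+\|f\|_U\big)^{\vartheta}\big(\|u\|_U+\|f\|_U\big)^{1-\vartheta}
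\end{equation}
for concentric balls $U_0\subset U'\subset\subset U$. The exponent $\vartheta\in(0,1)$ depends only on the ratios of the radii, and it tends to $1$ as $U'$ shrinks to $U_0$. This follows from the Carleman estimate for $\Delta$ with a radial weight, which absorbs the term $\nabla\log\ga_j\cdot\nabla u$, see \cite{LRL}.

By chains of balls, \eqref{three} extends to any ball $U_0$ and any compact subset $U'$ of a connected open set $U$. If $B_r(y)$ is removed from $U$ and $B_{2r}(y)$ from $U'$, chains of length $O(1+|\log r|)$ suffice. Then \eqref{three} holds with $\vartheta=cr^k$ and with $Mr^{-k}$ in place of $C$. If moreover $u=0$ on $\p\Ot$, we may take $U=\Ot\setminus B_r(y)$ and $U'=\Ot\setminus B_{2r}(y)$. Indeed, the energy inequality bounds $u$ in $U'$ in terms of $f$ and of $u$ on a shell around $y$. By H\"older's inequality, all these estimates can be integrated in the other variable.

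We begin by continuing $K$ at a fixed distance from the diagonal.

\begin{prop}\label{cross}
There is $\delta\in(0,1/10)$, depending only on $n$, such that the following holds with $\kappa=\delta/(200n)$. For $4/N\le r\le1/4$ there is $K_r\in\cD$, independent of $r$ where $\om>r$, such that
\begin{enumerate}
\item[(a)] $\|K_r\|_{\Ot^2}+\|LK_r\|_{\Ot^2}\le Mr^{-k}$,
\item[(b)] $K_r=K$ on $\{|x|\wedge|y|<1-\kappa,\ \om>r\}$,
\item[(c)] $LK_r$ is negligible on $\{|x|\wedge|y|<1+\delta,\ \om>1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s=1/32$ and $|z|=1-s$. Put
\[
V_0=B_s(z),\quad V=B_{2s}(z),\quad U_0=B_{1/4},\quad U=\Ot\setminus\overline{B_{3s}(z)},\quad U'=\Ot\setminus\overline{B_{6s}(z)} .
\]
Then $U\times V_0\subset\cR$ and $U_0\times V\subset\cR'$, and $K$ has norm at most $M$ on both sets.

Let $\mathcal H\subset L^2(V)$ be the space of solutions of $L_2e=0$. Restriction to $V_0$ is compact and injective on $\mathcal H$. So $\mathcal H$ has an orthonormal basis $(e_i)$ which is also orthogonal in $L^2(V_0)$, with $\sigma_i:=\|e_i\|_{V_0}\in(0,1]$ tending to $0$. For integers $0\le m\le N/4$ set
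\[
J^m(x,y)=\sum_{e^{-m-1}<\sigma_i\le e^{-m}}\sigma_i^{-2}e_i(y)\int_{V_0}K(x,y')e_i(y')\,dy' .
\]
On $U\times V_0$ this is an orthogonal projection of $K$ in the variable $y$. Hence
\[
\|J^m\|_{U\times V}\le Me^m,\qquad \|L_1J^m\|_{U\times V}\le e^{m+1-N},\qquad L_2J^m=0 .
\]
By solving a Dirichlet problem in $V$, we can write $K=K^0+O(e^{-N})$ in $L^2(U_0\times V)$, with $K^0(x,\cdot)\in\mathcal H$. There $J^m$ is, up to $O(e^{m-N})$, the $m$-th block of the expansion of $K^0$. Thus $\|J^m\|_{U_0\times V}\le M$, and \eqref{three} in $x$ gives $\|J^m\|_{U'\times V}\le Me^{(1-\vartheta_1)m}$ with $\vartheta_1=\vartheta_1(n)>0$.

Choose a ball $V_z'$, concentric with $V_0$ and slightly larger, such that the exponent $\vartheta_2$ of \eqref{three} for $V_0,V_z',V$ exceeds $1-\vartheta_1$. Restriction from $V$ to $V_0$ multiplies the norm of an $m$-th block by at most $e^{-m}$. Therefore
\[
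\|J^m\|_{U'\times V_z'}\le Me^{(1-\vartheta_1-\vartheta_2)m}.
\]
So $J_z=\sum_{m\le N/4}J^m$ has norm at most $M$ on $U'\times V_z'$, and $LJ_z$ is negligible there. Also $J_z-K$ is negligible on $U_0\times V_z'$, since the omitted blocks of $K^0$ contribute at most $Me^{-\vartheta_2N/4}$.

Finitely many balls $V_z'$ cover $\{1-s\le|y|\le1+2\delta\}$ for some $\delta=\delta(n)$. Let $J_z'$ be the functions obtained by exchanging the roles of the two variables. We claim that, where $\om>3/4$, any two of $K|_{\cR\cup\cR'}$, $J_z$, $J'_{z}$ differ by a negligible function on their common domain, once this is slightly shrunk.

For fixed $y\in V_z'$, the function $J_z(\cdot,y)$ is defined outside $B_{1/4}(y)$. Apply \eqref{three} in $x$, starting from $U_0$. In $\Ot\setminus B_{1/4}(y)$ this handles $J_z-J_{z'}$, and $J_z-K$ on $\cR$. In $B_1\setminus B_{1/4}(y)$ it handles $J_z-K$ on $\cR'$. These comparisons and their mirror images hold where $\om>1/2$. They show that $J_z-J'_{z'}$ is negligible when $x$ lies in a fixed ball inside $V'_{z'}\cap B_1$. One more application of \eqref{three}, in $V'_{z'}$, proves the claim.

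By the Caccioppoli inequality the gradients of the differences are negligible too. We patch these functions together with a fixed partition of unity, in which $K$ has weight $1$ on $\{|x|\wedge|y|\le1-\kappa\}$, and cut off outside their domains. Finally we multiply by a cutoff which vanishes for $\om<r/2$ and equals $1$ for $\om\ge r$. This gives $K_r$.
\end{proof}

To approach the diagonal we use the inverted coordinates $X=x/|x|^2$, $Y=y/|y|^2$, and the metrics
\[
g_t=e^{2t|X|^2}|dX|^2\quad\text{on }\R^n,\qquad t\ge1 .
\]
The sectional curvature of a plane $\Pi$ at $X$ is
\begin{equation}\label{curv}
-e^{-2t|X|^2}\big(4t+4t^2|X^\perp|^2\big),
\end{equation}
where $X^\perp$ is the component of $X$ orthogonal to $\Pi$. Thus $(\R^n,g_t)$ is a Hadamard manifold. Its distance $d_t$ is convex on the product $\R^n\times\R^n$, and $d_t(\cdot,0)^2$ has Hessian at least $2g_t$, see \cite{BH}.

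In the new coordinates $L_1=|X|^{2n}\widehat L_1$, where $\widehat L_1=\dv_X(\hat\ga_1\nabla_X)$ and $\hat\ga_1=|X|^{4-2n}\ga_1$, and similarly for $L_2$. We keep $\hat\ga_j$ for $|X|\ge1/5$ and extend it to $|X|<1/5$ as a positive Lipschitz function. Let
\[
\cO=\{\max(|X|,|Y|)<(1-2\kappa)^{-1}\},\qquad \mathcal C=\cO\cap\{\max(|X|,|Y|)>(1-\kappa)^{-1}\}.
\]
Here are the two estimates announced in the introduction.

\begin{prop}\label{hartogs}
There are $a_0,\sigma>0$, depending only on $n$, such that the following holds for $t\ge C$ and $\tau\ge e^{a_0t}$. Let $d=\frac12e^{-t/(1+\delta)^2}d_t$. Suppose that $\mu=(\mu_1,\mu_2)\in L^2(\cO)^2$ satisfies $\widehat L_2\mu_1-\widehat L_1\mu_2=F_0+F_1$, with $F_0$ supported in $\{d\le1\}$, and that
\[
\|\mu\|_{\cO}\le\tau,\qquad \|\mu\|_{\mathcal C\cap\{d>1\}}+\|F_1\|_{H^{-1}(\cO)}\le e^{-\tau^2}.
\]
Then there is $W\in H^2_0(\cO)$ with
\[
\|W\|_{H^2}\le\exp(\tau^{1-\sigma}),\qquad \|\mu-\widehat LW\|_{\cO\cap\{d>4\}}\le e^{-\tau}.
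\]
\end{prop}

\begin{prop}\label{carleman}
Let $t\ge C$, and let $d$ be any positive multiple of $d_t$, regarded as a function of $(x,y)$. If $u\in H^2(\R^{2n})$ is supported in $\{1/2<|x|,|y|<2,\ \om\le2t^{-2}\}$, then
\[
t\int_{\{d>1\}}d^{n-1}\big(|\nabla u|^2+\om^{-2}u^2\big)\,dx\,dy\le C\int_{\{d>1\}}d^{n-1}|Lu|^2\,dx\,dy .
\]
\end{prop}

No condition is imposed on $u$ at $\{d=1\}$. The first estimate gives the continuation we need.

\begin{prop}\label{cont}
There is $K^*\in\cD$ such that
\begin{enumerate}
\item[(i)] $LK^*$ is negligible on $\{|x|\wedge|y|<1+\delta/3,\ \om>N^{-c}\}$,
\item[(ii)] $K^*=K$ on $\{|x|\wedge|y|<1-2\kappa,\ \om>N^{-c}\}$,
\item[(iii)] $K^*$ has norm at most $M$ on $\{|x|\wedge|y|<1+\delta/3,\ \om>(\log N)^{-c}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a\ge a_0$ be a large constant depending on $n$. For integers $t$ put $\tau=e^{at}$ and $r=e^{-5t}$. We let $t$ run from the least $t_*$ for which $\tau\ge\sqrt{\log N}$ to $t^*=\lfloor c\log N\rfloor$. Here $c$ is so small that $r\ge4/N$ and that the negligible quantities met so far are much smaller than $e^{-\tau^2}$.

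Take $\chi\in C_c^\infty(B_4)$ with $\chi=1$ in $B_3$, and let $\mu=\chi(x)\chi(y)\widehat LK_r$ on $\cO$. We check that $\mu/M$ satisfies the assumptions of Proposition \ref{hartogs}. The bound on $\cO$ follows from (a). The bound on $\mathcal C\cap\{d>1\}$ follows from (b), because $d>1$ implies $\om>r$.

Since $\widehat L_1$ and $\widehat L_2$ commute, $\widehat L_2\mu_1-\widehat L_1\mu_2$ consists of commutators with $\chi(x)\chi(y)$ applied to $\widehat LK_r$. These are supported where $|x|\ge3$ or $|y|\ge3$. The part coming from $\{|x|\wedge|y|<1+\delta\}$ is negligible in $H^{-1}$ by (c). On the remaining part $|X|,|Y|\le(1+\delta)^{-1}$, so that $d<1$.

We obtain functions $W_t$, which we extend by zero to $\{|x|\wedge|y|\le1-2\kappa\}$. If $|y|<1+\delta/2$, the conformal factor of $d$ is at least $e^{ct}$ in a ball of fixed size around $Y$. Hence $d>4$ as soon as $\om>r_t:=e^{-ct}$, with $c$ independent of $a$. Therefore $\|W_t\|_{B_3^2}\le M\exp(\tau^{1-\sigma})$, and
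\begin{equation}\label{Wt}
L(K_r-W_t)\ \text{ has norm at most }Me^{-\tau}\text{ on }B_3^2\cap\{|x|\wedge|y|<1+\delta/2,\ \om>r_t\}.
\end{equation}

Fix $y$ with $1-2\kappa<|y|<1+\delta/2$. The function $W_{t+1}-W_t$ vanishes for $|x|<1-2\kappa$. By \eqref{Wt} it solves the first equation in $B_3\setminus B_{r_t}(y)$ with a small right-hand side. We apply \eqref{three}, with $\vartheta=cr_t^k$, and integrate in $y$. For $a$ large, this gives
\[
\|W_{t+1}-W_t\|\le Mr_t^{-k}\exp\big(-cr_t^k\tau+(e^a\tau)^{1-\sigma}\big)\le Me^{-t}
\]
on $\{|x|<2.9,\ |y|<1+\delta/2,\ \om>2r_t\}$. Summing over $t$, we find that $W:=W_{t^*}$ has norm at most $M$ on the part of this set where $\om>2r_{t_*}$. Note that $2r_{t_*}\le(\log N)^{-c}$.

Similarly, by \eqref{Wt} and (c), $LW$ is negligible on $\{|x|<3,\ |y|<1+\delta/2,\ \om>1\}$. Apply \eqref{three} with a fixed exponent, and then the Caccioppoli inequality. We find that $W$ and $\nabla W$ are negligible on $\{2.3<|x|<2.7,\ |y|<1+\delta/3\}$.

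The mirror images of these statements hold as well. Take $\chi_1\in C_c^\infty(B_{2.7})$ with $\chi_1=1$ in $B_{2.3}$, and $r=e^{-5t^*}$. Then $K^*=K_r-\chi_1(x)\chi_1(y)W$ satisfies (i)--(iii).
\end{proof}

Next we bound the singularity of $K^*$. Put
\[
\cE(r,\ell)=\int_{\{|y|<\ell,\ r<\om<1\}}\om^{n-3}|K^*|^2\,dx\,dy .
\]
By (ii), the bound on $K-G_1$, and the Caccioppoli inequality on dyadic shells,
\begin{equation}\label{anchor}
\int_{\{|y|<1-3\kappa,\ N^{-c}<\om<1\}}\big(\om^{n-1}|\nabla K^*|^2+\om^{n-3}|K^*|^2\big)\le C .
\end{equation}
Let $1<\ell_1<\ell_0<\ell\le1+\delta/3$ be fixed numbers, let $C\le t\le c\log N$, and let $(\log N)^{-3}\le R\le t^{-2}$. We claim that
\begin{equation}\label{growth}
\cE\big(e^{-t(\ell_1^{-2}-\ell_0^{-2})},\ell_1\big)\le M\,e^{(n-1)t((1-4\kappa)^{-2}-\ell_1^{-2})}\big(1+\cE(R/2,\ell)\big).
\end{equation}

To prove this, apply Proposition \ref{carleman} with $d=(10R)^{-1}e^{-t/\ell_0^2}d_t$ and $u=\eta(y)\zeta(\om/R)K^*$. Here $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. The cutoff $\eta$ is supported in $\{1-4\kappa<|y|<\ell\}$ and equals $1$ for $1-3\kappa\le|y|\le\ell_0$. On the support of $u$,
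\[
d=\big(1+O(1/t)\big)\frac{\om}{10R|y|^2}\,e^{t(|y|^{-2}-\ell_0^{-2})}.
\]
So $d>1$ forces $|y|<\ell_0$ and $\om>Re^{-t}$. On this set $Lu$ consists of three terms.
\begin{itemize}
\item The term containing $LK^*$ is negligible, by (i).
\item The commutator with $\eta$ is supported in $\{|y|<1-3\kappa\}$ and is controlled by \eqref{anchor}.
\item The commutator with $\zeta$ is supported in $\{R\le\om\le2R\}$. By the Caccioppoli inequality it is controlled by $M(1+\cE(R/2,\ell))$.
\end{itemize}
On the right-hand side of the Carleman estimate we bound $|y|^{-2}$ by $(1-4\kappa)^{-2}$. On the left we keep only the set where $1-3\kappa<|y|<\ell_1$ and $e^{-t(\ell_1^{-2}-\ell_0^{-2})}<\om<R$, on which $d>1$. The remaining parts of the integral defining $\cE$ are bounded by \eqref{anchor} and by $\cE(R/2,\ell)$. This proves \eqref{growth}.

We use \eqref{growth} twice. First take $R=2(\log N)^{-c}$ as in (iii), $t=k\log\log N$ with $k$ large, and $(\ell_1,\ell_0,\ell)=(1+\frac\delta5,1+\frac\delta4,1+\frac\delta3)$. This gives $\cE((\log N)^{-3},1+\delta/5)\le M$.

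Then take $R=2(\log N)^{-3}$, $t=c\log N$ and $(\ell_1,\ell_0,\ell)=(1+\kappa,1+\frac\delta6,1+\frac\delta5)$. By the choice of $\kappa$,
\[
(n-1)\big((1-4\kappa)^{-2}-\ell_1^{-2}\big)\le\tfrac13\big(\ell_1^{-2}-\ell_0^{-2}\big).
\]
Hence for some $r=N^{-c}$, larger than the threshold in (i),
\begin{equation}\label{pole}
\cE(r,1+\kappa)\le Mr^{-1/3}\le r^{-1/2}.
\end{equation}

It remains to compare $K^*$ with $G_1$ for $y\in B_{1+\kappa}$. Let $\zeta_r$ be a cutoff in $\om$ which vanishes for $\om<2r$ and equals $1$ for $\om>4r$. Then $-L_1(\zeta_rK^*)$ is the sum of a negligible function and of $b=-[L_1,\zeta_r]K^*$, which is supported in $\{2r\le\om\le4r\}$. By \eqref{pole} and the Caccioppoli inequality in $x$, the $L^2$ norm of $b$ is at most $Cr^{-(n+1)/2-1/4}$. Therefore
\[
\Big\|\int|b(x,\cdot)|\,dx\Big\|_{B_{1+\kappa}}\le Cr^{-3/4}.
\]
Represent $\zeta_rK^*(\cdot,y)$ by means of $G_1$, and use \eqref{grad} to move the pole of $G_1$ to $y$. For $8r\le s\le1$ we obtain
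\begin{equation}\label{mono}
\|K^*-\phi(y)G_1\|_{\{|y|<1+\kappa,\ \om>s\}}\le Mr^{1/4}s^{1-n},\qquad \phi(y)=\int b(x,y)\,dx .
\end{equation}

Take again $\chi\in C_c^\infty(B_4)$ with $\chi=1$ in $B_3$. Integration by parts shows that $\phi$ differs negligibly from the flux
\[
\phi_0(y)=-\int K^*(x,y)\,L_1\chi(x)\,dx .
\]
On $B_{1+\delta/3}$ the function $L_2(\phi_0-1)$ is negligible by (i), and $\phi_0$ has norm at most $M$ by (iii). On $B_{1/2}$ we have $\|\phi_0-1\|\le C/N$, by (ii) and because $G_1$ has flux $1$. So \eqref{three} gives $\|\phi-1\|_{B_{1+\kappa}}\le N^{-c}$.

Choosing $s$ to be a small enough power of $1/N$ in \eqref{mono}, we get $\|K^*-G_1\|\le N^{-c}$ on $\{|y|<1+\kappa,\ \om>N^{-c}\}$. By symmetry the same holds for $K^*-G_2$ on the mirror image of this set. Together with (i), this proves Theorem \ref{step}, since passing to a ball of comparable radius changes all norms by bounded factors.\qed

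\section{Proof of Proposition \ref{hartogs}}\label{sechartogs}

We may assume $F_1=0$. Indeed, solve $(\widehat L_1+\widehat L_2)w=F_1$ in $H^1_0(\cO)$ and replace $\mu$ by $\mu-(w,-w)$. This changes $\mu$ by $O(e^{-\tau^2})$, which does not affect the argument below.

Let $g=e^{2\psi}|dX|^2$ be the multiple of $g_t$ whose distance is $d$. We write $\nabla_j,\Delta_j$ for the Riemannian gradient and Laplacian in the $j$-th variable, and $\nabla^2$ for the Hessian on the product. Put $\eta=\tau^{-1/k_0}$, where $k_0=k_0(n)$ will be large. We denote by $T$ any quantity bounded by $e^{kt}$, and by $\Theta$ any quantity bounded by $\eta^{-k}$, with $k$ independent of $k_0$. Once $k_0$ is fixed, we choose $a_0$ so large that $T\le\eta^{-1/4}$ for each of the finitely many quantities $T$ which occur.

\medskip\noindent\emph{A path of convex weights.}
Let $\varrho=d(\cdot,0)$. Let $\beta$ be $\max\{\varrho(X),\varrho(Y)\}$ minus its constant value on $\p\cO$. Then $\beta$ is convex, $\beta\le0$ in $\cO$, and $\beta\le-1/T$ in $\cO\setminus\mathcal C$. For $0\le s\le1$ put
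\[
\Psi^0_s=d-2+A(1-s)\beta+A^{-1}\big(\varrho(X)^2+\varrho(Y)^2\big).
\]
Here $A=e^{kt}$ is so large that the last term is at most $1/4$ in $\cO$, and that $\Psi^0_0\le-1$ in $\cO\setminus\mathcal C$.

We have $\nabla^2\Psi_s^0\ge2A^{-1}(g\oplus g)$ in the sense of distributions, as one sees by smoothing the maximum and replacing $d$ by $\sqrt{d^2+\epsilon}$. Let $\Psi_s$ be the Euclidean mollification of $\Psi_s^0$ at scale $\eta$. Near $\overline\cO$, the function $\Psi^0_s$, the metric and its Christoffel symbols have Lipschitz constants at most $T$. So mollification changes $\Psi_s^0$, and the lower bound on its Hessian, by at most $T\eta$. Thus, in $\cO$,
\[
|\Psi_s-\Psi_s^0|\le\tfrac18,\qquad \nabla^2\Psi_s\ge A^{-1}(g\oplus g),\qquad \|\Psi_s\|_{C^4}\le\Theta .
\]

On the diagonal $\Psi_s\le-1$. By convexity along the geodesic from $X$ to $Y$, at every point where $\Psi_s>0$ we have $|\nabla_j\Psi_s|\ge1/d\ge1/T$ for $j=1,2$. At such points also $d>1$. Set
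\[
\Phi_s=\tau\,(\Psi_s)_+^2,\qquad \mathcal G_s=\{\Psi_s>\eta,\ \dist(\cdot,\p\cO)>\eta\}\subset\cO .
\]
On $\mathcal G_s$,
\begin{equation}\label{convex}
\nabla^2\Phi_s\ge\Theta^{-1}\tau\,(g\oplus g),\qquad |\nabla_j\Phi_s|\ge\Theta^{-1}\tau,\qquad \|\Phi_s\|_{C^4}\le\Theta\tau .
\end{equation}
Let $\chi\in C_c^\infty(\mathcal G_s)$ satisfy $0\le\chi\le1$ and $\|\chi\|_{C^2}\le\Theta$, and equal $1$ where $\Psi_s>2\eta$ and $\dist(\cdot,\p\cO)>2\eta$. Since $\beta=0$ on $\p\cO$,
\begin{equation}\label{dot}
|\p_s\Phi_s|\le T\tau\ \text{ in }\cO,\qquad |\p_s\Phi_s|\le T\tau\eta\ \text{ where }\chi\ne1 .
\end{equation}

\medskip\noindent\emph{A minimum problem.}
Put $m_1=\hat\ga_1(X)e^{2\psi(X)}$, $m_2=\hat\ga_2(Y)e^{2\psi(Y)}$ and $\mathcal L_j=m_j^{-1}\widehat L_j$. These operators commute and are symmetric for the measure $d\nu=m_1m_2\,dX\,dY$. Each differs from $\Delta_j$ by a first order operator with coefficients bounded by $T$. Define
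\[
I(s)=\min_{W\in H^2_0(\cO)}\int_\cO e^{2\Phi_s}|f|^2\,d\nu,\qquad f_j=m_j^{-1}(\mu_j-\widehat L_jW).
\]
The minimum is attained, because $\|W\|_{H^2}\le C\|\widehat LW\|$ on $H^2_0(\cO)$. The weight $\Phi_0$ vanishes outside $\mathcal C\cap\{d>1\}$ and is at most $T\tau$. Taking $W=0$, we get $I(0)\le\tau^3$.

Fix $s$, write $\Phi=\Phi_s$, and let $f$ correspond to the minimizer. The assumption on $\mu$ and the Euler--Lagrange equation give, in $\mathcal G_s$,
\[
\mathcal L_2f_1-\mathcal L_1f_2=0,\qquad \mathcal L_1(e^{2\Phi}f_1)+\mathcal L_2(e^{2\Phi}f_2)=0 .
\]
This system is elliptic, so $f\in H^2_{loc}(\mathcal G_s)$. Put $w=e^\Phi(-f_2,f_1)$ and $P_j=e^{-\Phi}\Delta_je^{\Phi}$. Norms and adjoints now refer to the Riemannian measure. The system yields
\begin{equation}\label{system}
|P_1^*w_1+P_2^*w_2|+|P_2w_1-P_1w_2|\le\Theta(|\nabla w|+\tau|w|)\quad\text{in }\mathcal G_s .
\end{equation}

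\medskip\noindent\emph{Concentration of the minimizer.}
We claim that
\begin{equation}\label{conc}
\|\chi^2w\|^2\le\Theta\tau^{-1}\|w\|_\cO^2 .
\end{equation}
By \eqref{system}, $|(\Delta_1+i\Delta_2)(w_1-iw_2)|\le\Theta(\tau|\nabla w|+\tau^2|w|)$. Multiplying by $\chi^2(w_1+iw_2)$ and integrating, we get $\|\chi\nabla w\|\le\Theta\tau\|w\|_\cO$. So $v=\chi^2w$ satisfies $\|\nabla v\|\le\Theta\tau\|w\|_\cO$, and \eqref{system} gives
\[
\mathcal Q:=\|P_1^*v_1+P_2^*v_2\|^2+\|P_2v_1-P_1v_2\|^2\le\Theta\tau^2\|w\|_\cO^2 .
\]
Expanding the squares and integrating by parts, we obtain the Morrey--Kohn--H\"ormander identity
\[
\mathcal Q=\sum_{j,l}\|P_lv_j\|^2+\sum_{j,l}\langle[P_j,P_l^*]v_l,v_j\rangle .
\]

Split $P_j$ into its symmetric part $S_j=\Delta_j+|\nabla_j\Phi|^2$ and its antisymmetric part $A_j=2\nabla_j\Phi\cdot\nabla_j+\Delta_j\Phi$. Since $[P_j,P_l]=0$, we have $[P_j,P_l^*]=2[A_j,S_l]-2[A_j,A_l]$. Use orthonormal frames, with the index $a$ in the $j$-th factor and $b$ in the $l$-th. Up to terms $O(\Theta\tau)\nabla+O(\Theta\tau^2)$,
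\[
[A_j,S_l]=4\Phi_{ab}(\Phi_a\Phi_b-\nabla_a\nabla_b),\qquad [A_j,A_l]=4\Phi_{ab}(\Phi_a\nabla_b-\Phi_b\nabla_a).
\]
Up to terms of the same kind, it follows that
\[
[P_j,P_l^*]=-8\,\Phi_{ab}(\nabla_a+\Phi_a)(\nabla_b-\Phi_b).
\]
With $V=(\nabla_1v_1-v_1\nabla_1\Phi,\ \nabla_2v_2-v_2\nabla_2\Phi)$, one more integration by parts gives
\[
8\int\nabla^2\Phi(V,V)\le\mathcal Q+\Theta\big(\tau\|v\|\|\nabla v\|+\tau^2\|v\|^2\big)\le\Theta\tau^2\|w\|_\cO^2 .
\]
On the other hand, by \eqref{convex},
\[
\|V\|^2=\sum_j\int\big(|\nabla_jv_j|^2+|\nabla_j\Phi|^2v_j^2+\Delta_j\Phi\,v_j^2\big)\ge\Theta^{-1}\tau^2\|v\|^2 .
\]
So the integral of $\nabla^2\Phi(V,V)$ is at least $\Theta^{-1}\tau^3\|v\|^2$, and \eqref{conc} follows.

\medskip\noindent\emph{Conclusion.}
The function $I$ is continuous. Using the minimizer at $s$ as a competitor at nearby values, we see that the upper right derivative of $I$ is at most $2\int\p_s\Phi_s\,e^{2\Phi_s}|f|^2d\nu$. By \eqref{dot} and \eqref{conc}, this is at most
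\[
(T\tau\eta+\Theta)\,I(s)\le\tau\eta^{1/2}I(s),
\]
provided $k_0$ is large. Hence $I(1)\le\tau^3\exp(\tau\eta^{1/2})$.

Let $W$ be the minimizer for $s=1$. We have $\Phi_1\ge0$ everywhere and $\Phi_1\ge3\tau$ where $d>4$. Both conclusions follow, with $\sigma=1/(3k_0)$.\qed

\section{Proof of Proposition \ref{carleman}}\label{seccarleman}

Let $g$ be the multiple of $g_t$ whose distance is $d$. In the original coordinates $g=e^{2\psi}|dx|^2$, with $\psi=t|x|^{-2}-2\log|x|+\mathrm{const}$. We keep the Riemannian notation of Section \ref{sechartogs}, and integrals refer to the Riemannian measure unless stated otherwise. By density we may assume that $u$ is smooth.

On the support of $u$ we have $t\om\le2/t$. So the geodesic from $x$ to $y$ stays within Euclidean distance $2\om$ of $y$, the function $\psi$ varies along it by $O(1/t)$, and $d$ is comparable to $e^{\psi(y)}\om$. By \eqref{curv}, the sectional curvatures $\mathcal K$ along it satisfy
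\begin{equation}\label{pinch}
c\,t\om^2\le-d^2\mathcal K\le Ct^2\om^2 .
\end{equation}
Let $F=d^2/2$. By the Hessian comparison theorem, the Hessian of $F$ in each variable separately is $g+O(t^2\om^2)$.

Put $U=e^{-(n-2)(\psi(x)+\psi(y))/2}u$. Let $\xi=\nabla_1U$, and let $\xi'$ be the parallel transport of $\nabla_2U$ from $y$ to $x$. Let $e=\nabla_1d$, and let $\xi^\perp$ be the component of $\xi$ orthogonal to $e$. Consider the vector fields
\[
V=(\nabla_1U,-\nabla_2U),\qquad Z=(\nabla_1F,-\nabla_2F).
\]
Then $Zd=0$, $ZU=d\,e\cdot(\xi+\xi')$ and $\dv Z=O(t^2\om^2)$.

Let $J$ be the Jacobi field along the geodesic, parametrized on $[0,1]$, whose end values are the components of $V$. The second variation formula and \eqref{pinch} give
\[
\nabla^2F(V,V)\ge\int_0^1\big(|J'|^2+c\,t\om^2|J^\perp|^2\big)\ge c\big(|\xi+\xi'|^2+t\om^2|\xi^\perp|^2\big).
\]

Let $\chi=\chi(d)$ be smooth and vanish near $d=0$. Multiply $\dv V=\Delta_1U-\Delta_2U$ by $\chi ZU$ and integrate by parts. Since $Zd=0$, we obtain
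\[
\int\chi\nabla^2F(V,V)+\int\frac{\chi'}{d}(ZU)^2=-\int\chi(\Delta_1U-\Delta_2U)ZU+\frac12\int\chi\,\dv Z\,\big(|\xi|^2-|\xi'|^2\big).
\]
If $\chi$ is nondecreasing, the second term can be dropped. As $n\ge3$, we may then pass to the limit and take $\chi=d^{n-3}$ for $d>1$ and $\chi=0$ otherwise. Using $|\xi|^2-|\xi'|^2=(\xi+\xi')\cdot(\xi-\xi')$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{pestov}
\int\chi\big(|\xi+\xi'|^2+t\om^2|\xi^\perp|^2\big)\le C\int\chi\big(d^2|\Delta_1U-\Delta_2U|^2+t^4\om^4|\xi|^2\big).
\end{equation}

To recover the radial derivative we fix $y$ and use the Rellich identity in $x$,
\[
\int\Delta_1U\,(Z_1\cdot\xi)=\int\Big(\tfrac12\dv Z_1\,|\xi|^2-\nabla Z_1(\xi,\xi)\Big),\qquad Z_1=d^{n-1}(d-1)_+\,e .
\]
The last integrand vanishes for $d<1$. For $d>1$ it equals
\[
d^{n-1}\Big[\big(-\tfrac12+O(t^2\om^2)\big)(e\cdot\xi)^2+O(1)|\xi^\perp|^2\Big].
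\]
Also $\dv(d^{n-2}e)\ge(2n-3)d^{n-3}$. This gives the Hardy inequality $\int\chi U^2\le C\int\chi d^2(e\cdot\xi)^2$, since the boundary term at $d=1$ has the favourable sign. We multiply both resulting inequalities by $e^{-2\psi(y)}$ and integrate in $y$, obtaining
\begin{equation}\label{rellich}
\int\chi\om^2\big(|\xi|^2+d^{-2}U^2\big)\le C\int\chi\om^2\big(|\xi^\perp|^2+d^2|\Delta_1U|^2\big).
\end{equation}
Now $t\om^2\le1$ and $t^4\om^2\le4$. For large $t$, \eqref{pestov} and \eqref{rellich} therefore yield
\begin{equation}\label{riem}
t\int\chi\om^2\big(|\xi|^2+|\xi'|^2+d^{-2}U^2\big)\le C\int\chi d^2\big(|\Delta_1U|^2+|\Delta_2U|^2\big).
\end{equation}

It remains to return to Euclidean quantities. By the conformal transformation law of the Laplacian,
\[
\Delta_1U=e^{-2\psi(x)}e^{-(n-2)(\psi(x)+\psi(y))/2}\big(\Delta_xu+O(t^2)u\big),
\]
and similarly for $\Delta_2U$. The Riemannian measure is $e^{n\psi(x)+n\psi(y)}dx\,dy$, and $t\le\om^{-1}$. Thus \eqref{riem} becomes
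\[
t\int_{\{d>1\}}d^{n-1}\big(|\nabla u|^2+\om^{-2}u^2\big)dx\,dy\le C\int_{\{d>1\}}d^{n-1}\big(|\Delta_xu|^2+|\Delta_yu|^2+t^4u^2\big)dx\,dy .
\]
Finally $t^4\le4\om^{-2}$ and $|\Delta_xu|+|\Delta_yu|\le C(|Lu|+|\nabla u|)$. For $t\ge C$ the lower order terms are absorbed by the left-hand side, and the proof is complete.\qed

\end{document}
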